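\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.3in,right=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\newenvironment{notas}{\medskip\noindent{\sc Notations}. }{\medskip}
\newenvironment{remks}{\medskip\noindent{\sc Remarks}. }{\medskip}
\newenvironment{ques}{\medskip\noindent{\sc Question}. }{\medskip}
\def\R{\mathbb R}
\def\bT{\mathbf T}
\def\bZ{\mathbf Z}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cV{\mathcal V}

\begin{document}

\title{A zero-one law for finite blocking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finite blocking, security, geodesic flow, invariant foliation, Jacobi fields, holonomy, symmetric spaces.}
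\subjclass[2020]{53C22, 53C24, 53C35, 37J35}

\begin{abstract}
We determine the closed real-analytic Riemannian manifolds in which a non-meagre set of pairs of points can be blocked by finitely many points. They are the finite quotients of products of flat tori, compact symmetric spaces and manifolds with periodic geodesic flow, and in these almost every pair can be blocked. For every other analytic metric, a generic pair cannot be blocked. No assumption is made on the dimension, the curvature or the conjugate points.
\end{abstract}

\maketitle

\section{Introduction and Main Results.}

Our starting point is a question asked by Gerber and Ku in \cite{GK}.

\begin{ques}
{\it For which Riemannian metrics, and for which pairs of points, can all the geodesics from one point to the other be intercepted by finitely many point obstacles?}
\end{ques}

Such pairs are called secure. In a closed flat manifold every pair is secure. Gutkin and Schroeder \cite{GS} proved that in a locally symmetric space of compact type the secure pairs contain an open dense set of full measure, and that in a closed one of noncompact type there are none. Lafont and Schmidt \cite{LS} showed that in a Blaschke manifold two obstacles suffice for almost every pair.

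In the other direction, there is no secure pair when the metric has positive entropy and no conjugate points \cite{BuG,LS}, or on a surface of genus at least two \cite{BaG}. A generic pair is insecure for a generic metric \cite{GK}. A non-flat two-torus has at least one insecure pair \cite{BaG}, and the conjecture stated in \cite{BuG,LS} predicts the same for every closed non-flat manifold. That conjecture concerns a single pair. It does not say which metrics behave like the symmetric spaces, where insecure pairs exist but are exceptional. The counting arguments of \cite{BuG,LS} do not say it either, because they break down in the presence of conjugate points.

We answer the question for all real-analytic metrics, up to a meagre set of pairs. We show that
\begin{itemize}
\item the set of secure pairs is either meagre or contains an open dense set of full measure;
\item the second case occurs only for the examples built from symmetric spaces and periodic geodesic flows.
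\end{itemize}

The method comes from the $C^1$ Arnol'd-Liouville theorem of Arnaud and Xue \cite{AX}. They study an invariant foliation for which no action of $\R^n$ is available. They observe that transverse regularity of the foliation controls the linearized flow on its normal bundle, and hence, by symplectic duality, on the symplectic orthogonal of the leaves. They then recover the dynamics by differentiating the invariance equations with respect to the parameters. We apply this scheme to a foliation that is not given in advance: it is produced by the orbit closures, and its equations are produced by the obstacles.

Throughout, $M$ is a closed connected real-analytic Riemannian manifold of dimension $n\geq2$. A \emph{segment} is a unit speed geodesic $\gamma:[0,\ell]\to M$ with $\ell>0$.

\begin{defi}
A pair $(x,y)\in M\times M$ is \emph{secure} if some finite subset of $M\setminus\{x,y\}$ meets every segment from $x$ to $y$.
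\end{defi}

\begin{defi}
A \emph{Besse manifold} is a closed Riemannian manifold whose geodesic flow is periodic. We call $M$ a \emph{model} if it has a finite Riemannian cover that is a Riemannian product of flat tori, compact symmetric spaces and Besse manifolds.
\end{defi}

\begin{theorem}\label{main}
Let $M$ be a closed connected real-analytic Riemannian manifold. The following assertions are equivalent:
\begin{enumerate}
\item the set of secure pairs is not meagre in $M\times M$;
\item it contains an open dense set of full measure;
\item $M$ is a model.
\end{enumerate}
\end{theorem}

\begin{remks}
\begin{enumerate}
\item Outside the models, ``meagre'' cannot be replaced by ``empty''. On any sphere of revolution, the loops at one pole are blocked by the other pole.
\item Condition (3) is not local. The mapping torus of an irrational rotation of the round $S^2$ is locally isometric to $S^2\times S^1$, but it is not a model.
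\item Analyticity is used in an essential way, and we prove nothing for $C^\infty$ metrics.
\end{enumerate}
\end{remks}

In a model, Jacobi fields grow at most linearly and the fundamental group is virtually abelian. An aspherical model is flat. This gives the following consequences.

\begin{cor}
A generic pair of points of $M$ is insecure in each of the following cases:
\begin{itemize}
\item the geodesic flow has positive topological entropy;
\item $\pi_1(M)$ is not virtually abelian;
\item $M$ is aspherical, for instance a torus, and is not flat;
\item $M$ is a surface that is neither flat nor Besse.
\end{itemize}
\end{cor}

\begin{cor}
Suppose that $M$ is simply connected and is not a Riemannian product. If it has a non-closed geodesic and a non-meagre set of secure pairs, then it is a symmetric space of rank at least two.
\end{cor}

\noindent{\bf Outline of the proof.}
\begin{itemize}
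\item In Section \ref{S2} we attach to the geodesic flow an invariant foliation $\bT$ on an open dense set, and we establish the duality used later.
\item In Section \ref{S3}, Baire's theorem turns obstacles into a smooth map $b(x,y)$, whose properties can be differentiated along $\bT$.
\item In Section \ref{S4} we treat the case where $b$ does not move when an endpoint slides along the geodesic. Then $M$ is Besse.
\item Section \ref{S5} is the core. When $b$ moves with both endpoints, the Jacobi equation splits and the leaves of $\bT$ are flat.
\item In Section \ref{S6} we close up geodesics and conclude with the holonomy group.
\item Appendix \ref{A} treats the models and lists two open problems.
\end{itemize}

Besides the idea of \cite{AX}, several ingredients are borrowed. The distribution $\bT$ is a tangent space in the sense of Glaeser \cite{Gl}, and its use on an open dense set recalls Gromov \cite{Gr}. Lemma \ref{Lsphere} is the classical description of a Lagrangian submanifold whose projection has constant rank. The final appeal to holonomy follows the pattern of the rank rigidity theorems \cite{Ba,MO}. The midpoint argument of the appendix is that of \cite{GS}.

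\section{An invariant foliation and its transverse dynamics}\label{S2}

This section uses no blocking assumption.

\begin{notas}
Let $\pi:SM\to M$ be the unit tangent bundle, $(\phi_t)$ the geodesic flow and $X$ its generator. For $z\in SM$ with geodesic $\gamma$, we write $T_zSM=\R X\oplus\cJ$. Here $\cJ$ is the space of normal Jacobi fields along $\gamma$, with the symplectic form
$$\omega(J,K)=\langle J',K\rangle-\langle J,K'\rangle .$$
We set $\Lambda(s)=\{J\in\cJ:J(s)=0\}$. A vector $z$ is \emph{recurrent} if it is so in both time directions. Such vectors are dense, by Poincar\'e's theorem.
\end{notas}

Consider the orbit relation
$$\cR=\{(z,\phi_tz):z\in SM,\ t\in\R\}\subset SM\times SM .$$
Let $\bT(z)$ be the set of $\tau\in T_zSM$ such that $dF(0,\tau)=0$ for every $C^\infty$ function $F$ that is defined near $(z,z)$ and vanishes on $\cR$.

\begin{proposition}\label{Phull}
On an invariant open dense set $\cU\subset SM$, $\bT$ is a smooth integrable distribution of locally constant rank. It contains $X$ and is invariant under the flow. Moreover:
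\begin{enumerate}
\item If a smooth function on an open subset of $\cU\times\cU$ vanishes on $\cR$, then so does its derivative, in either variable, along any vector field tangent to $\bT$.
\item Let $(c,\vartheta)$ be a chart near $z_0\in\cU$ in which the leaves are the level sets of $c$. There is a smooth map $h$ with $h(c,\vartheta,\vartheta)=c$ such that $c'=h(c,\vartheta,\vartheta')$ on $\cR$ near $(z_0,z_0)$. At such a point $(z,\phi_tz)$, the map induced by $D\phi_t$ on $TSM/\bT$ is $\partial_ch$.
\item If $\cD\supset\bT$ is a smooth flow-invariant distribution on an invariant open subset of $\cU$, then $[\bT,\cD]\subset\cD$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\cR$ is symmetric and invariant under $\phi_s\times\phi_{s'}$. So $\bT$ contains $X$ and is flow-invariant. For the same reason, at every $(z,z')\in\cR$ the spaces $\bT(z)$ and $\bT(z')$ are the common kernels of the partial differentials of the functions that vanish on $\cR$ near $(z,z')$. This gives (1).

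The function $\dim\bT$ is upper semicontinuous, so it is locally constant on an invariant open dense set $\cU$. Near $(z_0,z_0)\in\cU\times\cU$, choose a map $F$ vanishing on $\cR$ such that $d_2F(z_0,z_0)$ is onto and has kernel $\bT(z_0)$. Then $\bT(z)=\ker d_2F(z,z)$ nearby, so $\bT$ is smooth. By (1), the bracket of two sections of $\bT$ is again a section.

The implicit function theorem applied to $F=0$ gives $h$, and $h(c,\vartheta,\vartheta)=c$ because $\cR$ contains the diagonal. By (1), $\partial_\vartheta h=\partial_{\vartheta'}h=0$ on $\cR$. Differentiating $c(\phi_tz)=h(c(z),\vartheta(z),\vartheta(\phi_tz))$ in $z$ now proves (2).

In the chart, $\cD/\bT$ is a family of subspaces $D(c,\vartheta)$, and $D(c',\vartheta')=\partial_ch\cdot D(c,\vartheta)$ on $\cR$. By (1) we may differentiate this in $\vartheta'$ on the diagonal. There $\partial_{\vartheta'}\partial_ch=0$, since $\partial_{\vartheta'}h(c,\vartheta,\vartheta)=0$ for all $c$. Hence $D$ does not depend on $\vartheta$, which is (3).
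\end{proof}

\begin{notas}
Along a geodesic in $\cU$ we write $\bT=\R X\oplus T$, with $T\subset\cJ$ of dimension $d$. We denote by $T^\perp$ its symplectic orthogonal, and we put
$$V(s)=(\Lambda(s)+T)/T,\qquad K(s)=\Lambda(s)\cap T^\perp,\qquad E(s)=\{\tau(s):\tau\in T\}.$$
We also write $E(z)=E(0)$ and $L(z)=d\pi\,\bT(z)$. The vertical lift of $E(z)$ is denoted by $E^{\rm vert}$.
\end{notas}

The form $\omega$ identifies $\cJ/T$ with the dual of $T^\perp$, and $V(s)$ with the annihilator of $K(s)$. The next statement is the form that the duality of \cite{AX} takes here.

\begin{cor}\label{Cdual}
Suppose that $z\in\cU$ and $\phi_{\ell_j}z\to z$. Then $V(s+\ell_j)\to V(s)$ whenever $T\cap\Lambda(s)=0$, and $|J(\ell_j)|\to|J(0)|$ for every $J\in T^\perp$.
\end{cor}

\begin{proof}
By Proposition \ref{Phull}(2), the action of $D\phi_{\ell_j}$ on the normal bundle tends to the identity. Since $D\phi_{\ell_j}$ is symplectic, so does its action on the dual bundle $T^\perp$.
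\end{proof}

\begin{defi}
We say that $\bT$ is \emph{flat} on a nonempty invariant open set $\cV\subset\cU$ if, on $\cV$, every element of $T$ is a parallel field and $L$ has zero derivative along $E^{\rm vert}$.
\end{defi}

This holds trivially where $d=0$. In general it implies that $L(x,v')=L(x,v)$ for the unit vectors $v'\in L(x,v)$ near $v$.

\section{Obstacles give equations on the orbit relation}\label{S3}

From here until the end of Section \ref{S6}, the set of secure pairs is assumed to be non-meagre.

\begin{notas}
A segment is a pair $\sigma=(z,\ell)$. We write $z=(x,v)$ and $z'=\phi_\ell z=(y,w)$, and we set $e(\sigma)=(x,y)$ and $\iota(\sigma)=(z,z')$. The segment is \emph{regular} if its endpoints are not conjugate, that is, if $e$ is a local diffeomorphism at $\sigma$. Regular segments form an open dense set. A \emph{branch} is a smooth local section of $e$.
\end{notas}

Let $b$ be a smooth map from an open subset of $M\times M$ to $M$, with partial differentials $A=\partial_xb$ and $B=\partial_yb$. We say that $b$ \emph{blocks near} $\sigma$ if every segment $\gamma$ close to $\sigma$ satisfies $\gamma(t)=b(x,y)$, where $t$ depends smoothly on the segment.

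We can then \emph{slide} the endpoints, that is, restrict the complete geodesic of $\sigma$ to $[s,s']$ with $(s,s')$ near $(0,\ell)$. The blocking time becomes a function $t(s,s')$. With $u=\dot\gamma(t)$, $\lambda=\partial_st$ and $\mu=\partial_{s'}t$, we have
\begin{equation}\label{Eslide}
Av=\lambda u,\qquad Bw=\mu u .
\end{equation}

\begin{proposition}\label{Pblock}
There are an open set $W\subset M\times M$, a smooth map $b:W\to M$ with $A$ and $B$ of constant rank, and a nonempty open set $\cO\subset e^{-1}(W)$ of regular segments with $z\in\cU$, such that:
\begin{enumerate}
\item $b$ blocks near every $\sigma\in\cO$;
\item $d$ and the signs of $\lambda$ and $\mu$, taken in $\{-,0,+\}$, are constant on $\cO$;
\item $\iota(\cO)$ is dense in $\cR$ near each of its points.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Countably many candidates.} Countably many branches cover the regular segments. Each of them gives a smooth map $(x,y)\mapsto$ midpoint.

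Now take two branches, possibly equal, and two parameters at which the squared distance between the two geodesics has a nondegenerate critical point. These data form a second countable manifold that is locally diffeomorphic to $M\times M$. We cover it by countably many local sections. Each section gives a smooth map $(x,y)\mapsto$ the marked point of the first geodesic. Let $\mathfrak B$ be the countable family of all the maps of these two kinds.

Let $(x,y)$ be a secure regular value of $e$. Every segment from $x$ to $y$ contains a \emph{connecting} one, that is, one whose interior avoids $x$ and $y$. Consider an obstacle. If connecting segments pass through it with two non-parallel velocities, it is the value at $(x,y)$ of a map of the second kind. Otherwise at most two connecting segments pass through it, and we replace it by their midpoints. So $(x,y)$ is blocked by the values of finitely many members of $\mathfrak B$.

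\emph{Baire's theorem.} The critical values of $e$ form a meagre set, by Sard's theorem. Hence there are $b_1,\dots,b_N\in\mathfrak B$ and an open set $W$ such that the pairs blocked by the $b_i(x,y)$ are non-meagre in every open subset of $W$. We shrink $W$ so that all the partial differentials have constant rank.

In any open set of regular segments over $W$, a non-meagre set of segments passes through some $b_i(x,y)$. Restrict the ratio $t/\ell$ to one of countably many short compact intervals. This gives countably many closed conditions, so one of them holds on an open set. The corresponding arcs are embedded, so the time is smooth there. Therefore the segments near which some $b_i$ blocks are dense in $e^{-1}(W)$.

\emph{Choice of a type.} Sort these segments according to $i$, $d$ and the signs of $\lambda$ and $\mu$. Keep the regular ones with $z\in\cU$ near which these data are constant. We obtain finitely many open sets $\cO_\alpha$ whose union is dense in $e^{-1}(W)$.

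Since recurrent vectors are dense, the pairs $(z,\phi_\ell z)$ with $\ell>0$ are dense in $\cR$. So the closures of the sets $\iota(\cO_\alpha)$ cover the part of $\cR$ lying above $W$. One of them contains a nonempty relatively open subset $\cR_0$ of $\cR$. Take $\cO=\cO_\alpha\cap\iota^{-1}(\cR_0)$.
\end{proof}

Points (3) of this proposition and (1) of Proposition \ref{Phull} give the following principle.

\medskip
\noindent$(\ast)$ {\it If a smooth function on an open subset of $\cU\times\cU$ vanishes on $\iota(\cO)$, then so do all its iterated derivatives along $\bT$, in both variables.}
\medskip

If $d=0$, then $\bT$ is flat on some open set and we can go directly to Section \ref{S6}. In Sections \ref{S4} and \ref{S5} we assume $d\geq1$.

\section{A stationary obstacle forces closed geodesics}\label{S4}

Our aim here is the following result.

\begin{proposition}\label{Pstat}
If $\lambda\mu=0$ on $\cO$, then $M$ is Besse.
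\end{proposition}

\begin{lemma}\label{Lclosed}
Suppose that $\exp(t(z)v)=\exp(-t(z)v)$ for all $z=(x,v)$ in a nonempty open subset of $SM$, where $t$ is smooth and positive. Then $M$ is Besse.
\end{lemma}

\begin{proof}
Along a geodesic we have $\gamma(s+t(s))=\gamma(s-t(s))$. Differentiating and taking norms gives $|1+t'|=|1-t'|$. So $t'=0$ and the two velocities agree, that is, $\phi_{2t(z)}z=z$. By the first variation formula, $t$ is locally constant. By analyticity, $\phi_{2t}$ is the identity.
\end{proof}

Reversing the segments if necessary, we assume $\mu=0$, so that $Bw=0$. Let $k+1=\dim\ker B$. We work on a branch near some $\sigma\in\cO$. For fixed $x$, the fibres of $b(x,\cdot)$ are ruled by the geodesics from $x$. So $\exp_x^{-1}$ maps each fibre to a piece of cone over a $k$-dimensional submanifold $\cF$ of $S_xM$.

\begin{lemma}\label{Lsphere}
The blocking time $t$ is constant on each fibre. If $k\geq1$, then $\cF$ is an open subset of a round $k$-sphere.
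\end{lemma}

\begin{proof}
The first variation formula reads $dt=\langle u,db\rangle-\langle v,dx\rangle$. So $t$ is constant on the fibres of the constant rank map $\Phi=(x,b)$, and locally $t=\bar t\circ\Phi$ with $\bar t$ smooth. The covector $(-v,u)-d\bar t$ then annihilates the tangent space of the image of $\Phi$, which has codimension $k+1$. Along a fibre, $v$ therefore stays in an affine subspace of dimension at most $k+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pstat}]
Choose $\sigma$ and $\tau\in T$ with $\tau(0)\neq0$. The existence of such a $\tau$ is an open condition on $\sigma$. We claim that the affine span of $\cF$ contains the origin.

Suppose it does not. Then for $y$ near $\gamma(\ell)$ there is a linear form $\psi_y$ on $T_xM$, depending smoothly on the fibre through $y$, such that
$$\psi_y(\exp_x^{-1}y)=|\exp_x^{-1}y| .$$
Let $z_\varepsilon$ be a curve in the leaf of $z$ with initial velocity $\tau$, and let $\gamma_\varepsilon$ be its geodesic. Apply $(\ast)$ to the equation $Bw=0$, with $z$ fixed. For $s'$ near $\ell$ we get $\partial_{s'}b(x,\gamma_\varepsilon(s'))=O(\varepsilon^\infty)$. Put $\psi^\varepsilon=\psi_{\gamma_\varepsilon(\ell)}$ and $\xi^\varepsilon(s')=\exp_x^{-1}\gamma_\varepsilon(s')$. Then
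\begin{equation}\label{Econe}
\psi^\varepsilon(\xi^\varepsilon(s'))^2-|\xi^\varepsilon(s')|^2=O(\varepsilon^3).
\end{equation}

Write $\xi^\varepsilon(s')=s'v+\varepsilon\xi_1(s')+\cdots$ and $\psi^\varepsilon=\psi_0+\varepsilon\psi_1+\cdots$. The Taylor coefficients of $\xi^\varepsilon$ extend meromorphically to $s'\in\R$. They are regular at $0$, where $\xi_1(0)=\tau(0)$. So \eqref{Econe} also holds near $s'=0$.

The term of order $\varepsilon$ in \eqref{Econe} gives $\psi_0(\xi_1)+s'\psi_1(v)=\langle v,\xi_1\rangle$, hence $\psi_0(\tau(0))=0$. The term of order $\varepsilon^2$, at $s'=0$, gives $\psi_0(\tau(0))^2=|\tau(0)|^2$. This contradicts $\tau(0)\neq0$ and proves the claim.

Thus $k\geq1$ and $\cF$ is an open subset of a great sphere. On $\cF$ we have $\exp_x(tv')=b$ with $t$ constant. By analyticity this holds on the whole great sphere, and in particular for $v'=-v$. The argument applies to an open set of segments, so Lemma \ref{Lclosed} concludes.
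\end{proof}

\section{A moving obstacle makes the leaves flat}\label{S5}

We now prove the main step.

\begin{proposition}\label{Pmove}
If $\lambda\mu\neq0$ on $\cO$, then either $M$ is Besse or $\bT$ is flat on some invariant open set.
\end{proposition}

\subsection{The derivative of the obstacle along the leaves}

By \eqref{Eslide}, $A$ and $B$ induce maps $A^\perp$ and $B^\perp$ between the normal spaces of the geodesic. Differentiating the blocking relation gives
\begin{equation}\label{Einterp}
J(t)=A^\perp J(s)+B^\perp J(s')\qquad\text{for all }J\in\cJ .
\end{equation}
So $B^\perp$ is singular exactly when the times $s$ and $t$ are conjugate. As $\mu\neq0$, this does not happen for generic $s'$. Since $B$ has constant rank, it is invertible on $W$. The same holds for $A$.

Put $\theta=B^{-1}A$. For fixed $y$, this is a $1$-form in $x$ with values in $T_yM$. On $\iota(\cO)$ we have
\begin{equation}\label{E1}
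\theta(v)\wedge w=0 .
\end{equation}
By $(\ast)$, it follows that $\bT$ contains no nonzero vertical vector at $z$ or at $z'$. Thus $T\cap\Lambda(s)=T\cap\Lambda(s')=0$.

\begin{lemma}\label{La}
For $\sigma\in\cO$ there is $a\in GL(T)$, independent of $(s,s')$, such that $1-a$ is invertible and, for all $\tau\in T$,
$$B^\perp\tau(s')=(a\tau)(t),\qquad A^\perp\tau(s)=((1-a)\tau)(t).$$
\end{lemma}

\begin{proof}
Let $m(z,z')$ be the unit vector $\operatorname{sign}(\lambda)Av/|Av|$ at $b(x,y)$. On $\iota(\cO)$ it lies on the orbit of $z$. If $F$ vanishes on $\cR$ near $(z,\phi_tz)$, then $F(z,m(z,z'))$ vanishes on $\iota(\cO)$. By $(\ast)$, $d_2m$ therefore maps $\bT(z')$ into $\bT(\phi_tz)$. Modulo $X$ this defines $a\in\operatorname{End}(T)$ and gives the first formula.

Let $p$ be a local projection onto the space of orbits near $\phi_tz$. On $\iota(\cO)$, the derivatives of $p\circ m$ along $X$ vanish in both variables. Differentiate these two equations in $z'$ along a section of $\bT$ that commutes with $X$. This shows that $a$ does not depend on $(s,s')$.

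The second formula follows from \eqref{Einterp}. The invertibility of $a$ and $1-a$ follows from that of $B^\perp$ and $A^\perp$.
\end{proof}

\subsection{The Jacobi equation splits}

Fix $\sigma\in\cO$ with $z$ recurrent. Call $(s,s')\in\R^2$ \emph{generic} if the two times are not conjugate and $T\cap\Lambda(s)=T\cap\Lambda(s')=0$. For such a pair and $\tau\in T$, let $J_\tau$ be the Jacobi field with
$$J_\tau(s)=0,\qquad J_\tau(s')=\tau(s').$$
The classes of the $J_\tau$ form the $d$-dimensional space
$$\bZ(s,s')=V(s)\cap V(s')\subset\cJ/T .$$
It is the annihilator of $\cK(s,s')=K(s)\oplus K(s')$. All these objects are meromorphic in $(s,s')$.

\begin{proposition}\label{Psplit}
The space $\bZ(s,s')$ is constant.
\end{proposition}

We argue by contradiction, in three steps. Since $\bZ$ is symmetric in $(s,s')$, it then depends on each of the two variables. Exchanging the endpoints replaces $a$ by $1-a$, so we may assume $a\neq-1$.

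\medskip
\noindent{\it Step 1: a second obstacle, at the linear level.}
By \eqref{Einterp} and Lemma \ref{La}, $J_\tau-a\tau\in\Lambda(t)$ for $(s,s')$ near $(0,\ell)$. We show that, on a smaller open set, there is an analytic function $t_2$ such that $(s,t_2)$ is generic and $J_\tau-a^2\tau\in\Lambda(t_2)$.

Fix $s$ near $0$ such that $\bZ(s,\cdot)$ is not constant. This excludes only isolated values of $s$. The graphs
$$\cG(s')=\{(J_\tau,\tau):\tau\in T\}\subset\Lambda(s)\times T$$
extend to an analytic curve in the Grassmannian, defined for all $s'\in\R$. This curve is immersed. Indeed, suppose its derivative vanished at some $s_1$. Differentiating $(J-\tau)(s')=0$ would give $(J-\tau)'(s_1)=0$ for every $(J,\tau)\in\cG(s_1)$. Then $J=\tau\in T\cap\Lambda(s)=0$, which is absurd.

Let $\delta(J,\tau)=(J,a\tau)$. The function $\varphi=t(s,\cdot)$ satisfies
\begin{equation}\label{Ereparam}
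\cG(\varphi(s'))=\delta\,\cG(s'),\qquad\text{and hence}\qquad\bZ(s,\varphi(s'))=\bZ(s,s').
\end{equation}
Two immersed analytic arcs that share a half-arc coincide near its endpoint. So $\varphi$ continues as a monotone analytic function as long as both $s'$ and $\varphi(s')$ stay bounded.

Suppose one of these two numbers tended to infinity while the other had a finite limit. The curve $\bZ(s,\cdot)$ extends analytically to $\R$, so by \eqref{Ereparam} it would have a limit at $+\infty$ or at $-\infty$. But Corollary \ref{Cdual} gives $\bZ(s,s'+\ell_j)\to\bZ(s,s')$ for generic $(s,s')$, along sequences $\ell_j\to\pm\infty$. So $\bZ(s,\cdot)$ would be constant, which we excluded. Hence $\varphi$ is a diffeomorphism of $\R$, and $\cG(\varphi\circ\varphi(s'))=\delta^2\cG(s')$.

Now let $s$ vary. For almost every $(s,s')$ near $(0,\ell)$, the equation $\cG(t_2)=\delta^2\cG(s')$ has a solution with $(s,t_2)$ generic. Since $\cG$ is immersed, these solutions lie on countably many analytic graphs over the $(s,s')$-plane. On one of them the equation holds on a set of positive measure, hence identically. This gives $t_2$. We put $t_1=t$.

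\medskip
\noindent{\it Step 2: the level curves of $t_1$ and $t_2$ have proportional slopes.}
If $P$ and $\tilde P$ are families of Jacobi fields vanishing at a variable time $t$, then
\begin{equation}\label{Epos}
\omega(P,d\tilde P)=-\langle P'(t),\tilde P'(t)\rangle\,dt .
\end{equation}
Consider the positive definite forms on $T$
$$q_0(\tau,\tau)=|J_\tau'(s)|^2,\qquad q_1(\tau,\tau)=|(J_\tau-\tau)'(s')|^2 .$$
For $i=1,2$, write $J_\tau-a^i\tau=J_{(1-a^i)\tau}+(J_{a^i\tau}-a^i\tau)$. Pair this with $dJ_{\tilde\tau}$ and apply \eqref{Epos} to each of the three terms. We obtain a bilinear form $q^{(i)}$ on $T$ with
$$q^{(i)}\,dt_i=q_0((1-a^i)\,\cdot\,,\,\cdot\,)\,ds+q_1(a^i\,\cdot\,,\,\cdot\,)\,ds' .$$
In particular $\partial_{s'}t_i\neq0$. The slope $\rho_i=-\partial_st_i/\partial_{s'}t_i$ satisfies the matrix identity
$$-\rho_i\,q_1q_0^{-1}=(a^{-i}-1)^{\mathsf T}.$$
Therefore $\rho_1\neq0$, and $a^{-1}+1$ is the scalar $\rho_2/\rho_1$. So $\rho_2/\rho_1$ is a constant different from $0$ and $1$.

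\medskip
\noindent{\it Step 3: an identity that fails on the diagonal.}
If $d=n-1$, then $\bZ=\cJ/T$ is constant, so we may assume $K(s)\neq0$. Take $s$ near $0$ and a local analytic frame $k_j(s)$ of $K(s)$. The space $\cK(s,s')$ is spanned by the $k_j(s)$ and the quotients $(k_j(s')-k_j(s))/(s'-s)$. So it extends analytically and symmetrically across the diagonal, where it equals $K+\dot K$. By \eqref{Epos}, $\omega(k,\dot k)=-|k'(s)|^2$ for every section $k$ of $K$. Hence $\cK$ is symplectic near the diagonal, and therefore off a proper analytic subset of the plane.

For $\zeta,\tilde\zeta\in\cJ/T=(T^\perp)^*$, let $[\zeta,\tilde\zeta]$ be the symplectic product of their restrictions to $\cK(s,s')$. If $\bZ(s,s')\subset V(t)$ and $T\cap\Lambda(t)=0$, then $K(t)$ is a Lagrangian subspace of $\cK$. In that case $[\ ,\ ]$ vanishes on $V(t)$. This applies to $t=s$, $s'$, $t_1$ and $t_2$.

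Fix a scalar product on $\cJ/T$, and let $\zeta(s,s')$ be the orthogonal projection of a fixed vector onto $\bZ(s,s')$. It is symmetric in $(s,s')$. We denote its partial derivatives by indices. Along a level curve of any of the four times, $\zeta$ stays in a fixed space $V(t)$. So its first and second derivatives along that curve have zero bracket. For $s$ and $s'$ this reads
$$[\zeta_1,\zeta_{11}]=[\zeta_2,\zeta_{22}]=0 .$$
Put
$$\Delta=[\zeta_1,\zeta_2],\qquad P=2[\zeta_1,\zeta_{12}]+[\zeta_2,\zeta_{11}],\qquad Q=[\zeta_1,\zeta_{22}]+2[\zeta_2,\zeta_{12}].$$
For the level curves of $t_i$, which are tangent to $\partial_1+\rho_i\partial_2$, the condition becomes
$$\big(\Delta\,\partial_1\log|\rho_i|+P\big)+\rho_i\big(\Delta\,\partial_2\log|\rho_i|+Q\big)=0 .$$
By Step 2, the two parentheses are the same for $i=1$ and $i=2$, while $\rho_1\neq\rho_2$. So both vanish. Eliminating $\rho_1$ by cross-differentiation gives
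\begin{equation}\label{Eweb}
\Delta\,(\partial_2P-\partial_1Q)=P\,\partial_2\Delta-Q\,\partial_1\Delta .
\end{equation}
Both sides are meromorphic, so \eqref{Eweb} holds near the diagonal.

On the diagonal, symmetry gives $\zeta_1=\zeta_2=:\eta$ and $\zeta_{11}=\zeta_{22}$. With $\nu=[\eta,\zeta_{12}]$, we find
$$\Delta=0,\qquad P=Q=2\nu,\qquad\partial_1\Delta=\nu,\qquad\partial_2\Delta=-\nu .$$
So \eqref{Eweb} reads $0=-4\nu^2$.

It remains to compute $\nu$. For a section $k$ of $K$, differentiate $\zeta(s,s')\cdot k(s)=0$ in $s'$ and then in $s$. On the diagonal this gives $\eta\cdot k=0$ and $\zeta_{12}\cdot k=-\eta\cdot\dot k$. By the first equation, the restriction of $\eta$ to $\cK$ is $\omega(k_0,\cdot)$ for some $k_0\in K(s)$. By the second, $|\nu|=|\omega(k_0,\dot k_0)|=|k_0'(s)|^2$.

Hence $k_0=0$, and $\frac d{ds}\zeta(s,s)=2\eta$ belongs to $\bZ(s,s)$. The sections $\zeta$ span $\bZ$, so $\bZ(s,s)$ is constant. Then $\cK(s,s)$ is a fixed space containing every $K(s)$. Thus $\cK(s,s')$ and $\bZ(s,s')$ are constant. This contradiction proves Proposition \ref{Psplit}.\qed

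\begin{cor}\label{Csplit}
Let $\sigma\in\cO$. If $J(0)=0$ and $J'(0)\in E(0)$, then $J(\ell)\in E(\ell)$.
\end{cor}

\begin{proof}
By continuity we may assume that $z$ is recurrent. The fields whose class lies in $\bZ$ take their values in $E(s)$ for generic $s$, and hence for all $s$ near $0$ or $\ell$. Those vanishing at $0$ form a $d$-dimensional space. Their derivatives at $0$ lie in $E(0)$, so they fill it.
\end{proof}

\subsection{The leaves project to submanifolds of constant curvature}

We first derive two more equations from \eqref{E1}. Derivatives of $\theta$ are taken in $x$, with $y$ fixed. Sliding $x$ in \eqref{E1} gives, on $\iota(\cO)$,
\begin{equation}\label{E2}
(\nabla_v\theta)(v)\wedge\theta(v)=0 .
\end{equation}

Next fix $z'$, and pull $\theta$ back to $SM$ as a form $\bar\theta$ with values in $T_yM/\R w$. Let $\tau$ be a section of $\bT$ that commutes with $X$. By $(\ast)$ and \eqref{E1}, the derivative of $\bar\theta(X)$ along $\tau$ vanishes at $z$. By Lemma \ref{La}, $\bar\theta(\tau)=(a^{-1}(1-a)\tau)(\ell)$ does not depend on $s$. Hence $d\bar\theta(X,\tau)=0$. In other words, on $\iota(\cO)$,
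\begin{equation}\label{E3}
d\theta(v,\xi)\wedge\theta(v)=0\qquad\text{for all }\xi\in L(z).
\end{equation}

Let $\cV$ be the union of the orbits of the initial vectors of the segments of $\cO$. It is open.

\begin{lemma}\label{Lumb}
Along each geodesic of $\cV$, there are a function $f$ and a $d$-dimensional space of parallel fields $e$ such that $T$ consists of the fields $fe$.
\end{lemma}

\begin{proof}
Let $\sigma\in\cO$, $\tau\in T$ and $\xi=\tau(0)$. Write $(\nabla_v\theta)(v)=\beta\,\theta(v)$. Congruences below are modulo $w$.

Let $J(0)=0$ and $J'(0)=\xi$. By Corollary \ref{Csplit}, $J(\ell)=\tilde\tau(\ell)$ for some $\tilde\tau\in T$. We may differentiate \eqref{E2} along $(J,J)$ because $\cO$ is open, and along $(0,\tilde\tau)$ by $(\ast)$. The difference $(J,J-\tilde\tau)$ fixes $x$ and $y$, and moves $v$ in the direction $\xi$. So
$$(\nabla_\xi\theta)(v)+(\nabla_v\theta)(\xi)\equiv\beta\,\theta(\xi).$$
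By \eqref{E3}, the two terms on the left are congruent. Differentiating \eqref{E1} along $(\tau,0)$ gives
$$(\nabla_\xi\theta)(v)+\theta(\tau'(0))\equiv0 .$$
Hence $\tau'(0)=-\frac\beta2\tau(0)$, with the same $\beta$ for all $\tau$. This holds for all $s$ near $0$. So the lemma is true near $s=0$, and everywhere by analyticity.
\end{proof}

The fields $e$ of Lemma \ref{Lumb} satisfy $R(e,\dot\gamma)\dot\gamma=\kappa e$, where $\kappa=-f''/f$ extends to a smooth function on $\cV$. Let $\cD$ be spanned by $X$ and the Jacobi fields that take their values in the span of the fields $e$. It is a smooth flow-invariant distribution on $\cV$. Where $f\neq0$, it equals $\bT\oplus E^{\rm vert}$. Put $r=d+1\geq2$.

\begin{lemma}\label{Ltg}
Where $f\neq0$, the space $L$ has zero derivative along $E^{\rm vert}$. There $\cD$ is integrable, and its leaves are locally open subsets of $SN$, where $N\subset M$ is totally geodesic of dimension $r$.
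\end{lemma}

\begin{proof}
Let $Y$ and $\tau$ be sections of $E^{\rm vert}$ and $\bT$. By Proposition \ref{Phull}(3), $[Y,\tau]\in\cD$. So the derivative of $d\pi(\tau)$ along $Y$, which is $d\pi[Y,\tau]$, lies in $L$. This proves the first claim.

It follows that $E^{\rm vert}$ is integrable, its leaves being pieces of great spheres. So $\cD$ is integrable. Its leaves have dimension $2r-1$, and $\pi$ has constant rank $r$ on them. A leaf therefore projects locally onto a submanifold $N$ with tangent space $L$, and it is open in $SN$. The field $X$ is tangent to the leaf. So the second fundamental form of $N$ vanishes on an open set of directions at each point, and hence identically.
\end{proof}

\begin{lemma}\label{Lcc}
If $\sigma\in\cO$, the submanifold $N$ through $z$ has constant curvature near $x$.
\end{lemma}

\begin{proof}
Let $N'$ be the submanifold through $z'$. The map $\phi_\ell$ sends $SN$ to $SN'$ locally, and the leaves of $\bT$ in $SN'$ are graphs over $N'$. For $\tilde v\in S_xN$ near $v$, let $z'(\tilde v)$ be the point above $y$ on the leaf of $\phi_\ell(x,\tilde v)$.

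By $(\ast)$, the left sides of \eqref{E2} and \eqref{E3} vanish to infinite order along the graph of $\phi_\ell$, inside the manifold of pairs $(\tilde z,\tilde z')$ with $\tilde z'$ on the local leaf of $\phi_\ell\tilde z$. Evaluated at $((x,\tilde v),z'(\tilde v))$, with $\xi\in T_xN$ fixed, they therefore vanish to infinite order at $\tilde v=v$. They are homogeneous polynomials in $\tilde v$. So they vanish for all $\tilde v\in T_xN$.

Now fix $y$. The segments near $\sigma$ that end at $y$ and are tangent to $N'$ belong to $\cO$. Their initial points fill a neighbourhood of $x$ in $N$. So \eqref{E2} and \eqref{E3} hold for all vectors tangent to this neighbourhood.

For independent $\tilde v$ and $\xi$, the vector $d\theta(\tilde v,\xi)$ is parallel to both $\theta(\tilde v)$ and $\theta(\xi)$, so it is zero. Thus $\theta|_N$ is the differential of an immersion of $N$ into $T_yM$. By \eqref{E2}, this immersion maps geodesics into straight lines. After a linear projection, we get a chart of $N$ in which geodesics are straight. By Beltrami's theorem \cite{Be}, a metric admitting such a chart has constant curvature.
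\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmove}]
By Lemma \ref{Lcc} and analyticity, $\kappa$ is constant along each geodesic of $\cV$. It is also locally constant along $E^{\rm vert}$ at the initial vectors of $\cO$.

Suppose that $\kappa>0$ at one of these vectors, hence on an open set of them. Put $t=\pi/\sqrt\kappa$. The Jacobi fields $\sin(\sqrt\kappa s)e$ show that $v'\mapsto\exp_x(tv')$ is constant on an open subset of the unit sphere of $L(z)$. By analyticity it is constant on the whole sphere. Lemma \ref{Lclosed} shows that $M$ is Besse.

Otherwise $\kappa\leq0$ on $\cV$, so $f^2$ is convex. Lemma \ref{Lumb} shows that $T\subset T^\perp$. If $z$ is recurrent, Corollary \ref{Cdual} shows that $f^2$ is bounded along sequences tending to $+\infty$ and to $-\infty$. So $f$ is constant. By continuity, $T$ consists of parallel fields everywhere on $\cV$. By Lemma \ref{Ltg}, $\bT$ is flat on $\cV$.
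\end{proof}

\section{Closed geodesics and holonomy}\label{S6}

Besse manifolds are models. So the implication (1)$\Rightarrow$(3) of Theorem \ref{main} reduces to the following statement.

\begin{proposition}\label{Pmodel}
If $\bT$ is flat on $\cV$, then $M$ is a model.
\end{proposition}

Let $\tilde M$ be the universal cover of $M$.

\begin{lemma}\label{Lclose}
For a dense set of vectors $v$ above $\cV$, there are $\ell>0$ and a deck transformation $g$ such that $\phi_\ell v'=dg(v')$ for every parallel translate $v'$ of $v$ along a path in $\tilde M$.
\end{lemma}

\begin{proof}
Fix $z_0\in\cV$ and put $r=d+1$. The distribution $\bT$ is horizontal. So we can choose the chart of Proposition \ref{Phull}(2) with $\vartheta=\vartheta_0\circ\pi$, where $\vartheta_0$ is a local submersion from $M$ to $\R^r$.

For $\xi\in T_xM\setminus\{0\}$, write $z_\xi=(x,\xi/|\xi|)$ and $z'_\xi=\phi_{|\xi|}z_\xi$. Suppose that $z_\xi\in\cV$ and $|\xi|\geq1$, and let $\xi$ move in $L(z_\xi)$. The corresponding Jacobi fields are linear multiples of parallel fields. So $d\exp_x$ maps $L(z_\xi)$ isometrically onto $L(z'_\xi)$, and both $z_\xi$ and $z'_\xi$ move at most twice as fast as $\xi$.

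By recurrence, there is $\xi$ with $|\xi|\geq2$ such that $z_\xi$ and $z'_\xi$ are $\varepsilon$-close to $z_0$. By flatness, $L(z_\xi)$ does not change when $\xi$ moves in it. Move $\xi$ in this space so that $\vartheta(z'_\xi)$ runs along a straight line to $\vartheta_0(x)$. This displaces $\xi$, $z_\xi$ and $z'_\xi$ by $O(\varepsilon)$, uniformly in $|\xi|$. For small $\varepsilon$ we reach a regular zero of the map
$$(x,\xi)\mapsto\vartheta_0(\exp_x\xi)-\vartheta_0(x).$$
Near it, the zero set is a manifold of dimension $2n-r$. On this manifold $\vartheta'=\vartheta$, hence $c'=c$ by Proposition \ref{Phull}(2). So it consists of closed geodesics, and their length $\ell$ is constant by the first variation formula. We obtain a submanifold $\mathcal P\subset SM$ of dimension $2n-r$, close to $z_0$, that is fixed pointwise by $\phi_\ell$.

A Jacobi field $J$ tangent to $\mathcal P$ is periodic. For $\tau\in T$, the function $\langle J,\tau\rangle$ is affine and bounded, so $J'\perp E$. The vectors of $T_zSM$ satisfying this condition form a space of dimension $2n-r$, which must be $T_z\mathcal P$. In particular $T_z\mathcal P$ contains all the horizontal vectors.

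Lift a small piece of $\mathcal P$ to $\tilde M$. On it, $\phi_\ell=dg$ for some deck transformation $g$. Transport a vector $v$ of this piece along an analytic path. It stays in the piece for a short time, so the identity $\phi_\ell v'=dg(v')$ holds along the whole path. The case of arbitrary paths follows by approximation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmodel}]
Let $\tilde M=\R^k\times M_1\times\dots\times M_p$ be the de Rham decomposition. By the Berger--Simons theorem \cite{Si}, either the holonomy group of $M_i$ is transitive on the unit sphere, or $M_i$ is an irreducible symmetric space.

Take $v=(v_0,v_1,\dots,v_p)$ as in Lemma \ref{Lclose}, with $v_i\neq0$ for $i\geq1$. The components of $v$ can be transported independently. So $g=(g_0,\dots,g_p)$ acts factor by factor, and $g_0$ is the translation by $\ell v_0$. Moreover,
$$\exp_x(\ell v_i')=g_i(x)$$
for every $x\in M_i$ and every parallel translate $v_i'$ of $v_i$ at $x$.

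Suppose that the holonomy of $M_i$ is transitive. Then all the geodesics from $x$ reach $g_i(x)$ after the length $\ell|v_i|$. So $M_i$ is compact. By the proof of Lemma \ref{Lclosed}, its geodesic flow has period $2\ell|v_i|$. Hence $M_i$ is Besse and $g_i^2=1$.

Suppose that $M_i$ is symmetric. The map $\exp_x$ is not injective, so $M_i$ is of compact type. Transvections act by parallel transport, so they commute with $g_i$. They generate the identity component of the isometry group, which is compact and semisimple. Its centralizer is finite, so $g_i$ has finite order.

Thus $M'=M_1\times\dots\times M_p$ is compact, and some power of $g$ is a translation of $\R^k$ by a positive multiple of $v_0$ that acts trivially on $M'$. The admissible vectors $v$ are dense in an open set, so these translations span $\R^k$. They generate a lattice in the deck group. The quotient of $\tilde M$ by this lattice is the product of a flat torus with $M'$, and it covers $M$ finitely.
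\end{proof}

Propositions \ref{Pblock}, \ref{Pstat}, \ref{Pmove} and \ref{Pmodel} prove (1)$\Rightarrow$(3). The implication (2)$\Rightarrow$(1) is clear, and (3)$\Rightarrow$(2) is proved below.

\appendix
\section{Security of the models, and open problems}\label{A}

Call a pair $(x,y)$ \emph{good} if the segments from $x$ to $y$ have only finitely many midpoints. A good pair is secure: every segment contains a connecting one, whose midpoint is neither $x$ nor $y$.

\begin{proposition}
In a model, the good pairs contain an open dense set of full measure.
\end{proposition}

\begin{proof}
Consider first a flat torus or a compact symmetric space, and let $s_m$ be the symmetry at $m$. A midpoint $m$ satisfies $s_m(x)=y$. The map $(x,m)\mapsto(x,s_m(x))$ is a smooth map between closed manifolds of the same dimension. Its regular values form an open set of full measure, and they have finite preimages.

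In a Besse manifold with period $\ell_0$, the segments $(z,\ell)$ and $(z,\ell+2\ell_0)$ have the same midpoint. The pairs of distinct points that are not conjugate along any segment of length at most $2\ell_0$ form an open set of full measure. Each of them is joined by finitely many such segments.

In a product, midpoints are taken factor by factor. In a finite quotient, they are the images of the midpoints of finitely many lifted pairs. So the property passes to all models.
\end{proof}

This completes the proof of Theorem \ref{main}. Two natural extensions are not covered by our arguments.

\begin{prob}
Does Theorem \ref{main} hold for $C^\infty$ metrics?
\end{prob}

\begin{prob}
If an analytic manifold is not a model, do its secure pairs have measure zero?
\end{prob}

\end{document}
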